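# The pressure metric on Hitchin components has unbounded curvature of both signs and is not Kähler

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every genus $g\ge2$ and every $d\ge3$, we prove that the sectional and Ricci curvatures of the pressure metric on the $\mathrm{PSL}_d(\mathbb R)$-Hitchin component are unbounded above and below. We also prove that this metric is not Kähler for any complex structure, even locally. Both results follow from an explicit blow-up limit, obtained by grafting along a separating curve whose two sides have equal entropy.

## 1. Introduction

Let $S$ be a closed oriented surface of genus $g\ge2$, and let $\Gamma=\pi_1(S)$. The Hitchin component $\mathcal H$ for $\mathrm{PSL}_d(\mathbb R)$ is a cell of dimension $N=(2g-2)(d^2-1)$ [Hi]. Write $\operatorname{sp}$ for spectral radius and put $\ell_\rho(\gamma)=\log\operatorname{sp}\rho(\gamma)$. Let $R_T(\rho)$ be the set of nontrivial conjugacy classes with $\ell_\rho\le T$. The entropy $h(\rho)$ is the exponential growth rate of $\#R_T(\rho)$. The *pressure metric* $\mathbf P$ is the Hessian at $\rho'=\rho$ of
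$$\mathbf J(\rho,\rho')=\frac{h(\rho')}{h(\rho)}\lim_{T\to\infty}\frac1{\#R_T(\rho)}\sum_{\gamma\in R_T(\rho)}\frac{\ell_{\rho'}(\gamma)}{\ell_\rho(\gamma)} .$$
Bridgeman, Canary, Labourie and Sambarino [BCLS] proved that $\mathbf P$ is an analytic Riemannian metric. On the Fuchsian locus it restricts to a multiple of the Weil–Petersson metric.

The Weil–Petersson metric is Kähler and negatively curved, and one would like to know whether these properties extend to $\mathbf P$. The curvature of $\mathbf P$ is among the open problems of Bridgeman, Canary and Sambarino [BCS, §7].

**Previous results.**

- Labourie and Wentworth [LW] computed $\mathbf P$ at Fuchsian points.
- For $d=3$, Dai [Da] showed that its first derivatives in Hitchin's coordinates vanish at Fuchsian points. For $d=3$ the Fuchsian locus is totally geodesic, so its tangent planes have the Weil–Petersson curvatures. These are negative and unbounded below.
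- Pollicott and Sharp [PS] found curvature of both signs for an analogous metric on spaces of metric graphs. See also Kao [Ka].
- For variants of $\mathbf P$, Blayac, Hamenstädt, Marty and Monti [BHMM] proved that grafting rays have finite length and create shortcuts between Fuchsian points. These are upper bounds on lengths and do not control curvature.
- For $d=3$, Kähler metrics extending the Weil–Petersson metric were constructed by Kim–Zhang [KZ], Labourie [La2] and Kim–Wan [KW].

To my knowledge, for no $g\geq 2$ and $d\ge3$ was it known whether $\mathbf P$ is negatively curved, or whether it is Kähler. We settle both questions in all cases.

**Theorem 1.** *Let $g\ge2$ and $d\ge3$.*

1. *There is a point of the metric completion of $(\mathcal H,\mathbf P)$ in every neighbourhood of which the sectional and Ricci curvatures are unbounded above and unbounded below. In particular, each takes every real value on $\mathcal H$.*
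2. *No nonempty open subset of $\mathcal H$ carries a complex structure for which $\mathbf P$ is Kähler.*

Thus the completion is not CAT($k$) for any $k$, and $\mathbf P$ is not locally isometric to any of the Kähler metrics above. The theorem concerns the original metric of [BCLS]. We make no claim about its variants for other length functions.

We deduce Theorem 1 from an asymptotic formula. Let $\mathfrak a$ be the space of real traceless diagonal $d\times d$ matrices.

**Theorem 2.** *Let $g\ge2$ and $d\ge3$. There are a geometric sequence $\varepsilon_n\to0$ and analytic maps $\Psi_n$ into $\mathcal H$, defined on open sets exhausting $\mathbb R\times\mathfrak a\times\mathbb R^{N-d}$, such that $\varepsilon_n^{-1}\Psi_n^*\mathbf P$ converges in $C^\infty_{\rm loc}$ to the Riemannian metric*
$$\mathbf G=\frac{h_0\,\kappa(z)}{\cosh\theta}\,(d\theta^2+q)+\sum_{k=1}^{N-d}\big(\mu_kp+(1-\mu_k)(1-p)\big)\,dy_k^2,\qquad p=\frac1{1+e^{2\theta}} .$$
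*Here $(\theta,z,y)$ are the coordinates, $h_0>0$, $\kappa$ is a positive function on $\mathfrak a$, and $q$ is a Riemannian metric on $\mathfrak a$. The constants $\mu_k$ lie in $[0,1]$, and $\mu_1=\mu_2=\mu_3=1$. Moreover $\Psi_{n+1}(0,0,0)=\Psi_n(0,z_*,0)$ for a fixed $z_*\in\mathfrak a$.*

**Method.** The key idea comes from [BHMM]. Grafting along a separating curve makes crossings of the curve exponentially rare, while positivity keeps the estimates uniform. The pressure metric then sees only the side of larger entropy.

We apply this idea where the two entropies are *equal*. As in a double well, an exponentially small change of parameters moves the equilibrium state from one side to the other. One should think of $p$ as the proportion of time spent on the first side. Deformations of that side have squared length proportional to $p$, which changes by a definite amount over a distance of order $\sqrt{\varepsilon_n}$. This produces curvature of order $\pm1/\varepsilon_n$.

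To compute the limit we use transfer operators on holomorphic functions, following Ruelle [Rue] and Pollicott [Po], on the complex cone of Rugh [Rug].

## 2. Theorem 2 implies Theorem 1

On each compact set, $\Psi_n^*\mathbf P$ is positive definite for large $n$. The dimensions agree, so $\Psi_n$ is a local diffeomorphism there. Hence the sectional and Ricci curvatures of $\mathbf P$ along $\Psi_n$, multiplied by $\varepsilon_n$, converge to those of $\mathbf G$.

The image of a compact set under $\Psi_n$ has diameter $O(\sqrt{\varepsilon_n})$. By the last assertion of Theorem 2, all these images converge to a single point of the completion. For part 1 it therefore suffices to find curvatures of both signs for $\mathbf G$.

Let $f_k(\theta)^2$ be the coefficient of $dy_k^2$, with $f_k>0$, and put $f=f_1=\sqrt p$. We use the curvature formulas for warped products [ON, Ch. 7]. Since $p'=-2p(1-p)$, we have
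$$\frac{f'}f=-(1-p),\qquad \frac{f''}f=(1-p)(1-3p),\qquad \Gamma^\theta_{\theta\theta}=-\tfrac12\tanh\theta=p-\tfrac12 .$$
Therefore
$$\sec(\partial_\theta,\partial_{y_1})=-\frac{f''-\Gamma^\theta_{\theta\theta}f'}{f\,|\partial_\theta|^2}=\frac{\cosh\theta}{2h_0\kappa}\,(1-p)(4p-1).$$
This is positive for $p>1/4$ and negative for $p<1/4$.

For the unit vector $e_1=\partial_{y_1}/f$, we have $\operatorname{Ric}(e_1,e_1)=-\operatorname{div}_{\mathbf G}\nabla\log f$. This is a positive multiple of
$$\frac d{d\theta}\Big[(1-p)\,(\cosh\theta)^{1-d/2}\prod_kf_k\Big].$$
The bracket is positive. It tends to $0$ as $\theta\to\pm\infty$, because $d\ge3$ and $f_k\le1$. So its derivative takes both signs. This proves part 1, whose last sentence follows from the connectedness of $\mathcal H$.

For part 2, suppose that an open set carries a parallel orthogonal complex structure $J$. For an analytic metric, the local and restricted holonomy groups agree [KN, Ch. II, Thm. 10.8]. As $\mathcal H$ is simply connected, $J$ extends to a parallel orthogonal complex structure on $\mathcal H$.

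Pull $J$ back by $\Psi_n$ and take a subsequential limit at the origin. We obtain $J_\infty$ with $J_\infty^2=-1$ which commutes with all curvature endomorphisms of $\mathbf G$. Put $e_j=\partial_{y_j}/f$ for $j\le3$. For $j=2,3$, the warped product formula gives
$$R(e_1,e_j)=-|\nabla\log f|^2\,e_1\wedge e_j\ne0 .$$
So $J_\infty$ preserves the images $\operatorname{span}(e_1,e_2)$ and $\operatorname{span}(e_1,e_3)$. It then preserves the line $\mathbb Re_1$, which is impossible. ∎

The rest of the paper proves Theorem 2.

## 3. Background

Fix a hyperbolic metric on $S$, so that $\Gamma$ acts on $S^1=\partial\mathbb H^2$. We lift Hitchin representations to $\mathrm{SL}_d(\mathbb R)$. A matrix or vector is *positive* if all its entries are positive. We use three known facts.

**(F1) Limit maps** [La1, FG]. A Hitchin representation $\rho$ is Anosov, with a continuous equivariant flag map $\xi=(\xi^1,\dots,\xi^{d-1})$ on $S^1$. Nontrivial elements have real eigenvalues of distinct moduli. For distinct points $\zeta_j$, the sum $\sum\xi^{k_j}(\zeta_j)$ is direct if $\sum k_j\le d$. The same holds for the dual representation. In particular, any infinitely many of the lines $\xi^1(\zeta)$ span $\mathbb R^d$, and any infinitely many of the hyperplanes $\xi^{d-1}(\zeta)$ intersect in $0$.

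If $\gamma_j\to\zeta$ and $\gamma_j^{-1}\to\zeta'$, then $\rho(\gamma_j)$ converges projectively to the rank one map with image $\xi^1(\zeta)$ and kernel $\xi^{d-1}(\zeta')$.

**(F2) Positivity** [FG]. Let $I\subset S^1$ be a closed arc with endpoints $\zeta\ne\zeta'$. Let $\Delta(I)\subset\mathbb{RP}^{d-1}$ be the open simplex with vertices $\xi^k(\zeta)\cap\xi^{d+1-k}(\zeta')$ that contains $\xi^1(\operatorname{int}I)$. Then $\rho(\gamma)\Delta(I)=\Delta(\gamma I)$, and
$$I\subset\operatorname{int}I'\ \Longrightarrow\ \overline{\Delta(I)}\subset\Delta(I').$$
Indeed, the four endpoint flags form a positive quadruple. So in a basis spanning $\Delta(I')$, the vertices of $\Delta(I)$ are the columns of a totally positive matrix. Their positive span is $\Delta(I)$, as one sees by expanding $I$ continuously to $I'$.

**(F3) Pressure forms** [BCLS, §§3–6 and Thm. 1.4]. Consider an analytic family of projective Anosov representations of a non-elementary hyperbolic group. Locally, the lengths $\ell_\rho$ are the periods of an analytic family of positive Hölder functions $f_\rho$ over a fixed transitive metric Anosov flow. The pressure form, defined as in §1, is positive definite on the character variety at every irreducible representation that is a smooth point of the representation variety and whose image contains an element with distinct eigenvalues.

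For a function $\Phi(x,x')$ of two points of a manifold, define a quadratic form by
$$\partial\partial'\Phi(\dot x_0)=\partial_t\partial_{t'}\Phi(x_t,x_{t'})\big|_{t=t'=0}.$$
Let $H(\rho,\rho')$ be the critical exponent of $\sum_{[\gamma]}e^{-s(\ell_\rho(\gamma)+\ell_{\rho'}(\gamma))/2}$. This records a point on Burger's Manhattan curve [Bu]. Put $U=1/H$.

**Lemma 3.** *In the setting of* (F3), *the pressure form equals $-4h\,\partial\partial'U$.*

*Proof.* Take an analytic path $\rho_t$. Put $\varphi_t=h(\rho_t)f_{\rho_t}$ and $\Phi=H(\rho_t,\rho_{t'})(f_{\rho_t}+f_{\rho_{t'}})/2$. Both $-\varphi_t$ and $-\Phi$ have pressure zero. At $t=t'=0$ we have $H_t=H_{t'}=\dot h/2$, so
$$\Phi_t=\Phi_{t'}=\tfrac12\dot\varphi,\qquad \Phi_{tt'}=H_{tt'}f+\tfrac12\dot h\dot f .$$
Integrate against the equilibrium state of $-\varphi_0$. The formulas for the first two derivatives of pressure [PP] give $\int\dot\varphi=0$ and
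$$\int\ddot\varphi=\operatorname{Var}(\dot\varphi)=4\int\Phi_{tt'}.$$
The first identity says that $\int\dot f=-(\dot h/h)\int f$. The pressure form is therefore
$$\frac{\int\ddot\varphi}{\int\varphi_0}=\frac{4H_{tt'}}h-\frac{2\dot h^2}{h^2}=-4h\,U_{tt'}.\qquad∎$$

## 4. Grafting coordinates

Cut $S$ along an essential separating simple closed curve into $S_1$ and $S_2$, of genera $g_1,g_2\geq1$. Then $\Gamma=\Gamma_1*_{\langle c\rangle}\Gamma_2$ with $\Gamma_i$ free. Let $J_1,J_2$ be the closed arcs bounded by the fixed points of $c$, labelled so that $\partial\Gamma_i\subset J_i$.

Let $\rho$ be Hitchin. Since $\rho(c)$ preserves $\Delta(J_1)$, its eigenvalues have the same sign. After conjugation,
$$\rho(c)=\pm C,\qquad C=\operatorname{diag}(\lambda_1,\dots,\lambda_d),\qquad\lambda_1>\dots>\lambda_d>0 .$$
The restriction $\rho|_{\Gamma_i}$ is projective Anosov. It is also irreducible over $\mathbb C$: by (F1), a nonzero invariant subspace contains one line $\xi^1(\zeta)$ with $\zeta\in\partial\Gamma_i$, hence infinitely many.

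It follows that evaluation at $c$ is a submersion $\operatorname{Hom}(\Gamma_i,\mathrm{SL}_d)\to\mathrm{SL}_d$ at $\rho|_{\Gamma_i}$ [Go, §3.7]. So the nearby representations sending $c$ to a diagonal matrix form a manifold. In it, choose a small analytic slice $X_i$ to conjugation by diagonal matrices. Then $X_i$ is a chart of the character variety of $\Gamma_i$, of dimension $(2g_i-1)(d^2-1)$. The map $C$ is a submersion from $X_i$ to the diagonal torus of $\mathrm{SL}_d$. Hence
$$X=\{(\rho_1,\rho_2)\in X_1\times X_2:\rho_1(c)=\rho_2(c)\}$$
is a manifold of dimension $N-d+1$. We shrink it to a ball.

For $x=(\rho_1,\rho_2)\in X$ and a diagonal matrix $A$ with positive diagonal, let $\rho_{x,A}$ equal $\rho_1$ on $\Gamma_1$ and $A\rho_2A^{-1}$ on $\Gamma_2$. These are the grafted representations. They form a connected family containing $\rho$, so they are Hitchin. Let $h_i$, $U_i$ and $\mathbf P_i$ denote the entropy, the function $U$ and the pressure form of $\Gamma_i$, pulled back to $X$.

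**Lemma 4.** *One can choose $\rho$ and $x_0\in X$ so that, at $x_0$, we have $h_1=h_2$, $d(h_1-h_2)\ne0$ and $\lambda_2>1$.*

*Proof.* Let $\mathcal T_i(L)$ be the Teichmüller space of $S_i$ with boundary length $L$. It is connected, and the critical exponent $\delta_i$ is an analytic function on it. We claim that, for all large $L$, the range of $\delta_i$ contains $[1/4,1/2]$.

Take translations of length $t$ along $2g_i$ equally spaced lines through a point of $\mathbb H^2$. For large $t$ they generate a Schottky group whose quotient has genus $g_i$ and one funnel. A cyclically reduced word of length $k$ has translation length at least $k(t-O(1))$. So the critical exponent tends to $0$, while the boundary length tends continuously to infinity. This gives values below $1/4$ for all large $L$.

Next fix $L$ and pinch an interior pants curve, keeping the other pants lengths fixed. An adjacent pants group converges algebraically to a non-elementary group with a parabolic element. Its exponent exceeds $1/2$ [Be]. Lower semicontinuity of the exponent [BJ] gives values above $1/2$, which proves the claim.

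By Sard's theorem, choose a regular value of $\delta_1$ in $[1/4,1/2]$. Glue two surfaces with this exponent, and let $\rho$ be the resulting Fuchsian point. On Fuchsian representations $h_i=2\delta_i/(d-1)$. So at $\rho$ we have $h_1=h_2$, and $d(h_1-h_2)$ is nonzero on $\ker dC$. Thus $(C,h_1-h_2)$ is a submersion there. At $\rho$ we also have $\lambda_2=e^{(d-3)L/2}\ge1$. A suitable nearby point $x_0$ has all three properties. ∎

Put $h_0=h_1(x_0)$ and $\bar u=(1/h_1+1/h_2)/2$. Choose analytic coordinates $(\mathsf w,\mathsf y)\in\mathbb R\times\mathbb R^{N-d}$ on $X$, centred at $x_0$, with
$$\mathsf w=\tfrac12(1/h_1-1/h_2).$$
Let $\mathbf p_i$ be the restriction of $\mathbf P_i|_{x_0}$ to the $\mathsf y$-directions. By (F3), $\mathbf p_1+\mathbf p_2$ is positive definite. Moreover
$$\dim\ker\mathbf p_2\ge N-d-\dim X_2\ge d^2-1-d\ge5 .$$
After a linear change of $\mathsf y$, we may therefore assume that
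$$\mathbf p_1=\sum\mu_k\,d\mathsf y_k^2,\qquad\mathbf p_2=\sum(1-\mu_k)\,d\mathsf y_k^2,\qquad\mu_1=\mu_2=\mu_3=1.\tag{1}$$

Define diagonal matrices, depending on $x$, by
$$D_n^+=\operatorname{diag}\big(1,(\lambda_d/\lambda_2)^n,1,\dots,1\big),\qquad D_n^-=\lambda_d^{\,n}\,(D_n^+)^{-1}C^{-n}.$$
The second entry of $D_n^-$ is $1$. For $j\ne2$, its $j$-th entry is $(\lambda_d/\lambda_j)^n$. Hence $D_n^\pm\to D^\pm$, where $D^+$ is the coordinate projection that kills the second coordinate, and $D^-$ is the projection onto coordinates $2$ and $d$.

Finally, put
$$\varepsilon_n=\lambda_d(x_0)^{nh_0/2},\qquad\Psi_n(w,z,y)=[\rho_{x,A}],\quad\text{where } x=(\varepsilon_nw,\sqrt{\varepsilon_n}\,y),\ \ A=e^zD_n^+(x).\tag{2}$$
Scalar multiples of $A$ give the same representation. So $\Psi_{n+1}(0,0,0)=\Psi_n(0,z_*,0)$, where $e^{z_*}$ is proportional to $D_1^+(x_0)$. The coordinate $\theta$ will replace $w$ in §8.

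## 5. Coding by positive matrices

Fix $i\in\{1,2\}$. The group $\Gamma_i$ is a Fuchsian Schottky group. So it has a symmetrized free basis $\mathcal S$ and pairwise disjoint closed arcs $I_a$, for $a\in\mathcal S$, with $a(S^1\setminus I_{a^{-1}})=\operatorname{int}I_a$. After conjugating the basis, $c=c_1\cdots c_m$ is cyclically reduced.

Let $\mathcal P$ be the set of reduced words of length $m$ that differ from $c$ and do not begin with $c_m^{-1}$. For $\omega\in\mathcal P$, let $\bar\omega$ be the first letter of $\omega^{-1}$.

**Lemma 5.** *The nontrivial double cosets in $\langle c\rangle\backslash\Gamma_i/\langle c\rangle$ have a system of representatives $\mathcal A_i$ consisting of a finite set $\mathcal F$ and all reduced words*
$$\omega\,a_1\cdots a_k\,\omega'^{-1}\qquad(\omega,\omega'\in\mathcal P,\ a_j\in\mathcal S,\ k\ge0).\tag{3}$$

*Proof.* Let $\mathsf L$ be the axis of $c$ in the Cayley tree. The set $F=\{1,c_1,\dots,c_1\cdots c_{m-1}\}$ is a fundamental domain for $\langle c\rangle$ on the vertices of $\mathsf L$. A double coset for which $\mathsf L\cap\alpha\mathsf L=\emptyset$ has exactly one representative $\alpha$ such that the shortest path from $\mathsf L$ to $\alpha\mathsf L$ runs from $F$ to $\alpha F$. The representatives of this kind with length at least $2m$ are exactly the words (3). Every other double coset contains a word of length less than $2m$. ∎

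For $\omega\in\mathcal P$, the arc $\omega_1\cdots\omega_{m-1}I_{\omega_m}$ meets $\partial\Gamma_i$ and avoids the fixed points of $c$. So it lies in $\operatorname{int}J_i$. Also, an element of $\Gamma_i\setminus\langle c\rangle$ sends $J_{3-i}$ to the closure of a different gap of $\partial\Gamma_i$. We obtain the inclusions
$$aI_b\subset\operatorname{int}I_a,\qquad\omega I_b\subset\operatorname{int}J_i,\qquad\omega^{-1}J_{3-i}\subset\operatorname{int}I_{\bar\omega},\qquad\alpha J_{3-i}\subset\operatorname{int}J_i,$$
whenever $ab$ and $\omega b$ are reduced and $\alpha\in\mathcal A_i$.

Apply (F2) to the representation $\rho_{x_0,\mathrm{Id}}$. Choose constant matrices $Z_a$, and diagonal sign matrices $E_i$, that carry the positive simplex to $\Delta(I_a)$ and $\Delta(J_i)$ respectively. For an invertible matrix $Q$, define functions of $x$ by
$$\begin{aligned}M_{ab}&=\pm Z_a^{-1}\rho_i(a)Z_b,&M^{\rm in}_{\omega b}&=\pm Q^{-1}E_i\,\rho_i(\omega)Z_b,\\ M^{\rm out}_\omega&=\pm Z_{\bar\omega}^{-1}\rho_i(\omega^{-1})E_{3-i}Q^{-1},\qquad&M_\alpha&=\pm Q^{-1}E_i\,\rho_i(\alpha)E_{3-i}Q^{-1}.\end{aligned}$$
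For $x=x_0$ and $Q=\mathrm{Id}$, the inclusions show that the signs can be chosen to make all these matrices positive. For a word $\alpha$ of the form (3), putting $a_{k+1}=\overline{\omega'}$, we have
$$M_\alpha=M^{\rm in}_{\omega a_1}M_{a_1a_2}\cdots M_{a_ka_{k+1}}M^{\rm out}_{\omega'}.\tag{4}$$
So their positivity amounts to finitely many open conditions. We fix a *positive* matrix $Q$ close to the identity, the same for $i=1,2$, and shrink $X$ so that all these matrices remain positive.

The subgroup $\langle c\rangle$ is malnormal in each $\Gamma_i$. By the normal form and conjugacy theorems for amalgams, every conjugacy class of $\Gamma$ that meets neither $\Gamma_1$ nor $\Gamma_2$ contains an element
$$\gamma=\prod_{j=1}^r\alpha_jc^{k_j}\beta_jc^{l_j},\qquad\alpha_j\in\mathcal A_1,\ \beta_j\in\mathcal A_2,\ k_j,l_j\in\mathbb Z.\tag{5}$$
This expression is unique up to cyclic permutation of the $r$ blocks. For $A=e^zD_n^+$, the matrix $\pm\rho_{x,A}(\gamma)$ is conjugate to
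$$\prod_{j=1}^r\lambda_d^{-n}\,M_{\alpha_j}\,B^+_{n,k_j}\,M_{\beta_j}\,B^-_{n,\,l_j+n},\qquad B^\pm_{n,k}(x,z)=Q\,e^{\pm z}D_n^\pm C^k\,Q.\tag{6}$$
Every matrix in this product is positive.

## 6. Transfer operators of the two sides

Put $\sigma(v)=\sum_j v_j$ and $o=(1/d,\dots,1/d)$, and define
$$\Omega=\{v\in\mathbb C^d:\ \sigma(v)=1,\ \operatorname{Re}(v_j\bar v_k)>0\text{ for all }j,k\}.$$
On $\overline\Omega$ we have $\operatorname{Re}v_j\ge|v_j|^2$. So $\Omega$ is a bounded domain in the hyperplane $\sigma=1$, star-shaped about $o$.

If $M$ is positive and $v\in\overline\Omega$, then $\operatorname{Re}\sigma(Mv)>0$ and $\operatorname{Re}\big((Mv)_j\overline{(Mv)_k}\big)>0$. So $v\mapsto M\cdot v=Mv/\sigma(Mv)$ maps $\overline\Omega$ into $\Omega$. These properties persist for complex matrices near $M$.

Let $\mathcal B$ be the Banach space of bounded holomorphic functions on $\Omega\times\Omega$. Using principal branches, define
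$$W^s(M,M')\phi\,(v,v')=\sigma(Mv)^{-s/2}\,\sigma(M'v')^{-s/2}\,\phi(M\cdot v,\,M'\cdot v').$$
This operator is compact by Montel's theorem. It depends holomorphically, in operator norm, on $s$ and on $M,M'$ near positive matrices.

Our parameters will come in pairs $(x,z)$ and $(x',z')$. For a matrix $M$ depending on $(x,z)$, write $W(M)=W^s(M(x,z),M(x',z'))$. For real parameters, $W(M_1M_2)=W(M_2)W(M_1)$.

Suppose that $M$ and $M'$ are products of positive multiples of matrices from a fixed compact set of positive matrices. The first and last factors force all entries of $M$ to be uniformly comparable. Hence they are comparable to $\operatorname{sp}M$, and likewise for $M'$. So for bounded real $s$ and real $v,v'\in\Omega$,
$$\|W^s(M,M')\|\asymp W^s(M,M')1\,(v,v')\asymp(\operatorname{sp}M\cdot\operatorname{sp}M')^{-s/2}.\tag{7}$$

From now on $\tau=1/s$ and $\tau_0=1/h_0$. Define
$$\mathcal R_i=\sum_{\alpha\in\mathcal A_i}W(M_\alpha).$$
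For a positive covector $\eta$, put $e_\eta(v,v')=\eta(v)^{-h_0/2}\eta(v')^{-h_0/2}$.

**Lemma 6.** *The function $U_i$ extends holomorphically near $(x_0,x_0)$. There is a holomorphic family of operators $\mathcal G_i(x,x',\tau)$ near $(x_0,x_0,\tau_0)$ such that, for real parameters with $\tau<U_i$, the series $\mathcal R_i$ converges absolutely and*
$$\mathcal R_i=\frac{\mathcal G_i}{U_i-\tau}.$$
*The value $\mathcal G_i^0$ at $(x_0,x_0,\tau_0)$ has the form*
$$\mathcal G_i^0\phi=\Big(\int\phi(v,v)\,d\nu_i(v)\Big)\int e_\eta\,d\nu_i^*(\eta).\tag{8}$$
*Here $\nu_i$ and $\nu_i^*$ are finite positive measures on compact sets of positive vectors in $\Omega$ and of positive covectors. Their supports span $\mathbb R^d$ and $(\mathbb R^d)^*$.*

*Proof.* **Step 1: a resolvent formula.** Define $\mathcal L:\mathcal B^{\mathcal S}\to\mathcal B^{\mathcal S}$, $\mathcal I:\mathcal B\to\mathcal B^{\mathcal S}$ and $\mathcal O:\mathcal B^{\mathcal S}\to\mathcal B$ by
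$$(\mathcal L\phi)_b=\sum_{a\ne b^{-1}}W(M_{ab})\phi_a,\qquad(\mathcal I\phi)_b=\sum_{\omega:\,\bar\omega\ne b}W(M^{\rm in}_{\omega b})\phi,\qquad\mathcal O\phi=\sum_\omega W(M^{\rm out}_\omega)\phi_{\bar\omega}.$$
By (4),
$$\mathcal R_i=\sum_{\alpha\in\mathcal F}W(M_\alpha)+\sum_{k\ge0}\mathcal O\mathcal L^k\mathcal I.\tag{9}$$

**Step 2: the leading eigenvalue.** Take real parameters. Positive matrices contract the Hilbert metric of the simplex. So infinite reduced words code a compact set of real points, on which $\mathcal L$ acts as the Ruelle operator of a Hölder potential over a mixing subshift of finite type.

The Ruelle–Perron–Frobenius theorem [PP, Thm. 2.2] gives a number $\chi>0$ and a probability measure $\mathsf m$ on this set. The measure charges every component and satisfies $\mathsf m\circ\mathcal L=\chi\,\mathsf m$. If $\mathsf m(\phi)=0$, then $\chi^{-k}\mathcal L^k\phi\to0$ uniformly on the coded set.

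By (7), $\|\mathcal L^k\|\asymp\chi^k$. So the functions $\chi^{-k}\mathcal L^k\phi$ are equicontinuous on compact sets. At a real point, $\mathcal L^j$ uses only values at points exponentially close, in $j$, to the coded set. Hence, if $\mathsf m(\phi)=0$, then $\chi^{-k}\mathcal L^k\phi\to0$ at every real point.

A holomorphic function that vanishes at all real points is zero. So the compact operator $\mathcal L|_{\ker\mathsf m}$ has no eigenvalue of modulus at least $\chi$. Thus $\chi$ is a simple, strictly dominant eigenvalue of $\mathcal L$. Its spectral projection is $\Pi\phi=\mathsf m(\phi)\psi$, where $\psi=\lim\chi^{-k}\mathcal L^k1$ is positive at real points.

**Step 3: the pole.** By (7), $\log\chi$ is the exponential growth rate in $k$ of $\sum e^{-s(\ell_x+\ell_{x'})/2}$, summed over cyclically reduced words of length $k$. These lengths are comparable to $k$ by the Anosov property. So $\partial\chi/\partial\tau>0$, and $\chi=1$ exactly when $\tau=U_i$.

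By analytic perturbation theory, $\chi$ and $\Pi$ extend holomorphically near $(x_0,x_0,\tau_0)$. So does $U_i$, by the implicit function theorem. Moreover, $(1-\mathcal L)^{-1}-\Pi/(1-\chi)$ is holomorphic there. The quotient $(1-\chi)/(U_i-\tau)$ is holomorphic, and it is positive at the base point. Now (9) gives $\mathcal G_i$, and shows that $\mathcal G_i^0$ is a positive multiple of the rank one operator $\mathcal O\Pi\mathcal I$.

**Step 4: the residue.** We use Patterson's construction. Take $x=x'=x_0$ and let $\tau\uparrow\tau_0$. On $(\Gamma_i\cup\partial\Gamma_i)^2$ consider the measures
$$(\tau_0-\tau)\sum_{\alpha\in\mathcal A_i}\sigma(M_\alpha o)^{-1/\tau}\,\delta_{(\alpha,\alpha^{-1})}.$$
Their masses tend to $\mathcal G_i^01(o,o)>0$. Let $\mathsf n$ be a weak limit. It is supported on $\partial\Gamma_i\times\partial\Gamma_i$.

The matrices $M_\alpha/\sigma(M_\alpha o)$ lie in a compact set of positive matrices. By (F1), they converge to $v(\zeta)\otimes\eta(\zeta')$ as $(\alpha,\alpha^{-1})\to(\zeta,\zeta')$. Here
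$$\mathbb Rv(\zeta)=Q^{-1}E_i\,\xi^1(\zeta),\qquad\ker\eta(\zeta')=QE_{3-i}\,\xi^{d-1}(\zeta'),\qquad\sigma(v)=\eta(o)=1 .$$
Therefore $\mathcal G_i^0\phi=\int\phi(v,v)\,e_\eta\,d\mathsf n$. Since this operator has rank one,
$$\mathcal G_i^0\phi=\frac{\mathcal G_i^0\phi\,(o,o)}{\mathcal G_i^01\,(o,o)}\;\mathcal G_i^01 .$$
This is (8), with $\nu_i$ and $\nu_i^*$ proportional to the images of $\mathsf n$ under $v$ and $\eta$.

Finally, restrict the sum to the words (3) with a prescribed admissible prefix $\omega a_1\cdots a_j$, where $j\geq1$. Up to finitely many terms, this replaces $\mathcal I$ in (9) by an operator $\mathcal I'$ whose only nonzero component is $W(M)$ for a positive matrix $M$. Since $\mathsf m(\mathcal I'1)>0$, the corresponding cylinder has positive $\mathsf n$-measure. The same holds for a prescribed suffix, because $\psi>0$. So both marginals of $\mathsf n$ have infinite support. By (F1), the supports of $\nu_i$ and $\nu_i^*$ span. ∎

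## 7. The coupling between the sides

Define
$$\mathcal T_n^\pm=\sum_{k\in\mathbb Z}W(B^\pm_{n,k}),\qquad B_k^\pm(z)=Q\,e^{\pm z}D^\pm C(x_0)^kQ,\qquad\mathcal T^\pm=\sum_{k\in\mathbb Z}W^{h_0}\big(B_k^\pm(z),B_k^\pm(z')\big).$$

**Lemma 7.** *Let $z,z'$ range over a small complex neighbourhood of a given point of $\mathfrak a$. Let $x,x',s$ be complex, with $|x-x_0|,\,|x'-x_0|,\,|s-h_0|<n^{-2}$. For large $n$, the operator $\mathcal T_n^\pm$ extends holomorphically to this region, and $\|\mathcal T_n^\pm-\mathcal T^\pm\|\to0$ uniformly on it.*

*Proof.* The diagonal entries of $D_n^\pm C^k$ are $\exp(k\log\lambda_j+nb_j)$, for fixed holomorphic functions $b_j(x)$. Let $t_{n,k}(x)$ be the exponent of the first entry that is maximal at $x_0$.

The matrix $D_n^+C^k$ has entries $\lambda_1^k$ and $\lambda_d^k$. The matrix $D_n^-C^k$ has entries $\lambda_2^k$ and $\lambda_d^k$. Since $\lambda_1>\lambda_2>1>\lambda_d$ at $x_0$, there is $\delta>0$ such that
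$$t_{n,k}(x_0)\ge\delta|k|,\qquad t_{n,k}(x)-t_{n,k}(x_0)=O\big((n+|k|)/n^2\big).\tag{10}$$

Put $\hat D_{n,k}=e^{-t_{n,k}}D_n^\pm C^k$. We claim that $\hat D_{n,k}(x)-\hat D_{n,k}(x_0)\to0$ uniformly in $k$. Fix a large constant $R$. If $|k|>Rn$, then the first entry (for $k>0$) or the last entry (for $k<0$) dominates all others by a factor exponential in $|k|$, both at $x$ and at $x_0$. If $|k|\le Rn$, then every exponent differs from its value at $x_0$ by $O(1/n)$. This proves the claim.

The matrices $\hat D_{n,k}(x_0)$ are nonnegative and diagonal, with largest entry $1$. So the matrices $Qe^{\pm z}\hat D_{n,k}(x)Q$ lie in a small complex neighbourhood of a compact set of positive matrices. The $k$-th summand of $\mathcal T_n^\pm$ therefore extends holomorphically as
$$e^{-s(t_{n,k}(x)+t_{n,k}(x'))/2}\;W(Qe^{\pm z}\hat D_{n,k}Q).$$
By (10), its norm is $O(e^{-\delta h_0|k|/2})$, uniformly for large $n$. For fixed $k$ it converges uniformly to the $k$-th summand of $\mathcal T^\pm$. Dominated convergence completes the proof. ∎

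Give $\mathbb Z^2$ the counting measure, and take its product with $\nu_1\otimes\nu_1^*\otimes\nu_2\otimes\nu_2^*$. On this measure space define
$$F_z(k,l,v_1,\eta_1,v_2,\eta_2)=\Big[\eta_1\big(B_k^+(z)v_2\big)\;\eta_2\big(B_l^-(z)v_1\big)\Big]^{-h_0/2}.$$
This decays exponentially in $|k|+|l|$, locally uniformly for $z$ in a complex neighbourhood of $\mathfrak a$. So $z\mapsto F_z$ is an analytic map into $L^2$.

We have $W^{h_0}(B,B')e_\eta\,(v,v)=\eta(Bv)^{-h_0/2}\eta(B'v)^{-h_0/2}$. Together with (8), this shows that for real $z,z'$ the rank one operator $\mathcal T^-\mathcal G_2^0\,\mathcal T^+\mathcal G_1^0$ has the eigenvalue
$$K(z,z')=\langle F_z,F_{z'}\rangle>0.\tag{11}$$

The next lemma shows that all $d-1$ grafting directions survive in the limit.

**Lemma 8.** *Put $\kappa(z)=\|F_z\|$. Then $q=\kappa^{-2}\big(2\|dF\|^2-d\kappa^2\big)$ is a Riemannian metric on $\mathfrak a$.*

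*Proof.* By Cauchy–Schwarz, $d\kappa^2\le\|dF\|^2$. So it suffices to show that $dF$ is injective. Suppose that $dF(\dot z)=0$, and take $k=l=0$. By continuity,
$$\frac{\eta_1(\dot B_0^+v_2)}{\eta_1(B_0^+v_2)}+\frac{\eta_2(\dot B_0^-v_1)}{\eta_2(B_0^-v_1)}=0$$
on the product of the four supports. The two terms depend on separate variables, so they are constants $a$ and $-a$. The supports span, so $\dot B_0^\pm=\pm aB_0^\pm$. This means that $\dot zD^+=aD^+$ and $\dot zD^-=aD^-$. The first equation gives $\dot z_j=a$ for $j\ne2$, and the second gives $\dot z_2=a$. Since $\dot z$ is traceless, $\dot z=0$. ∎

## 8. Proof of Theorem 2

Let $(w,z,y)$ and $(w',z',y')$ range over a small complex neighbourhood of a given real point. Define $x,x'$ by (2), and write $\varepsilon=\varepsilon_n$ and $\bar u'=\bar u(x')$. Define $V_n$, at first for real parameters, and $V_{i,n}$ by
$$U\big(\Psi_n(w,z,y),\Psi_n(w',z',y')\big)=\frac{\bar u+\bar u'}2+\varepsilon V_n,\qquad U_i(x,x')=\frac{\bar u+\bar u'}2+\varepsilon V_{i,n}.$$

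**Step 1: the two sides.** The function $U_i$ is symmetric, and $U_i(x,x)=1/h_i(x)$. By Lemma 3, its Taylor expansion at $(x_0,x_0)$ is
$$U_i(x,x')=\frac1{2h_i(x)}+\frac1{2h_i(x')}+\frac{\mathbf P_i|_{x_0}(x-x')}{8h_0}+O(|x|^3+|x'|^3).$$
So $V_{i,n}\to V_i$ uniformly, where
$$V_1=\frac{w+w'}2+\frac{\mathbf p_1(y-y')}{8h_0},\qquad V_2=-\frac{w+w'}2+\frac{\mathbf p_2(y-y')}{8h_0}.$$

**Step 2: the closed surface.** We claim that $V_n$ extends holomorphically and converges uniformly to
$$V=\frac{V_1+V_2}2-\sqrt{\Big(\frac{V_1-V_2}2\Big)^2+K(z,z')}.\tag{12}$$
For real parameters, $V$ is the smaller root $t$ of $(V_1-t)(V_2-t)=K$. In particular $V<\min(V_1,V_2)$.

Put $\tau=(\bar u+\bar u')/2+\varepsilon t$, with $t$ in a small complex disc around the value of $V$ at the given point. Then $x-x_0$, $x'-x_0$ and $s-h_0$ are $O(\sqrt\varepsilon)=o(n^{-2})$. So Lemma 7 applies, and
$$\big(\lambda_d(x)\lambda_d(x')\big)^{ns/2}=\varepsilon^2(1+o(1)).$$
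By Lemmas 6 and 7, the holomorphic family
$$\varepsilon^{-2}\big(\lambda_d(x)\lambda_d(x')\big)^{ns/2}\;\mathcal T_n^-\mathcal G_2\,\mathcal T_n^+\mathcal G_1$$
converges uniformly in norm to the rank one operator $\mathcal T^-\mathcal G_2^0\,\mathcal T^+\mathcal G_1^0$. By (11), for large $n$ it has a simple, strictly dominant eigenvalue $K_n$. This eigenvalue is holomorphic in all parameters, is real when they are real, and converges uniformly to $K$.

Now take real parameters. For large $n$ we have $\tau<U_1,U_2$. The operator
$$\mathcal N=\big(\lambda_d(x)\lambda_d(x')\big)^{ns/2}\;\mathcal T_n^-\mathcal R_2\,\mathcal T_n^+\mathcal R_1$$
therefore has spectral radius
$$\operatorname{sp}\mathcal N=\frac{K_n}{(V_{1,n}-t)(V_{2,n}-t)}.\tag{13}$$

Let $\ell,\ell'$ be the length functions of the two grafted representations. Let $\Sigma_r$ be the sum of $e^{-s(\ell+\ell')/2}$ over all expressions (5) with $r$ blocks. By (6) and (7), $\Sigma_r\asymp\|\mathcal N^r\|$, uniformly in $r$.

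Consider the series defining $H$. The classes that meet $\Gamma_1$ or $\Gamma_2$ contribute a finite amount, since $\tau<U_1,U_2$. The remaining classes contribute between $\sum_r\Sigma_r/r$ and $\sum_r\Sigma_r$. So the series converges if $\operatorname{sp}\mathcal N<1$ and diverges if $\operatorname{sp}\mathcal N>1$.

The right side of (13) is holomorphic and converges uniformly to $K/((V_1-t)(V_2-t))$. This limit equals $1$ at $t=V$, and for real parameters its $t$-derivative there is positive. After shrinking the neighbourhoods, Rouché's theorem shows that the right side of (13) equals $1$ at a unique point $t_n$ of the disc. This point is holomorphic in the other parameters and converges uniformly to $V$.

For real parameters, $t_n$ is real, and (13) crosses $1$ there with positive derivative. Hence $t_n=V_n$, which proves the claim.

**Step 3: differentiation.** By Cauchy's estimates, $V_n\to V$ with all derivatives. Restricting to the diagonal gives $h\circ\Psi_n\to h_0$ with all derivatives. Since $\partial\partial'(\bar u+\bar u')=0$, Lemma 3 gives
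$$\varepsilon_n^{-1}\Psi_n^*\mathbf P=-4(h\circ\Psi_n)\,\partial\partial'V_n\ \longrightarrow\ -4h_0\,\partial\partial'V\qquad\text{in }C^\infty_{\rm loc}.$$

It remains to compute this limit. Change coordinates by $w=\kappa(z)\sinh\theta$, and put
$$\varrho=\kappa\cosh\theta,\qquad\Xi=\Big(\frac{w+w'}2\Big)^2+\langle F_z,F_{z'}\rangle .$$
On the diagonal, the partial derivatives of (12) with respect to $V_1$ and $V_2$ are $\frac12(1-\tanh\theta)=p$ and $1-p$. The terms $\mathbf p_i(y-y')$ vanish to second order on the diagonal, and $\partial\partial'[\mathbf p_i(y-y')]=-2\mathbf p_i$. Therefore
$$-4h_0\,\partial\partial'V=4h_0\,\partial\partial'\sqrt\Xi+p\,\mathbf p_1+(1-p)\,\mathbf p_2.\tag{14}$$

On the diagonal we have $\Xi=\varrho^2$, and the differential of $\Xi$ in either argument is $\varrho\,d\varrho$. Also $\partial\partial'\Xi=\frac12dw^2+\|dF\|^2$. Using $dw^2-d\varrho^2=\kappa^2d\theta^2-d\kappa^2$, we get
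$$4\,\partial\partial'\sqrt\Xi=\frac{dw^2+2\|dF\|^2-d\varrho^2}{\varrho}=\frac\kappa{\cosh\theta}\,(d\theta^2+q).$$
By (1), the form (14) is exactly $\mathbf G$. It is positive definite by Lemma 8. The last assertion of Theorem 2 was noted after (2), since $\theta=0$ corresponds to $w=0$. ∎
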